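\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\bld}[1]{\textit{\textbf{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Noncontractible Periodic Reeb Orbits on Quotients of Star-Shaped Hypersurfaces}
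\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every dynamically convex contact form on a standard lens space of dimension $2n-1$ has at least $n$ simple noncontractible periodic Reeb orbits, provided that the order of the fundamental group has two prime factors which are large in terms of $n$. These orders have density one, the weights are arbitrary, and no nondegeneracy is assumed. The bound is sharp, and the best previous bound in this setting was two. We also prove that every strict contactomorphism of a star-shaped hypersurface has an invariant Reeb orbit. Hence every quotient by a free finite group of strict contactomorphisms, linear or not, carries a periodic Reeb orbit in each nontrivial free homotopy class.
\end{abstract}

\tableofcontents

\section{Introduction}

Lens spaces occur as regularised energy levels in celestial mechanics. Their noncontractible periodic orbits correspond to the periodic orbits with a symmetry on the covering sphere. Let $\Sigma\subseteq\C^n$, $n\ge2$, be a smooth compact star-shaped hypersurface which is invariant under
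\begin{equation}\label{eq:rotation}
\varphi(z_1,\dots,z_n):=\bigl(e^{2\pi ik_1/m}z_1,\dots,e^{2\pi ik_n/m}z_n\bigr),\qquad \gcd(k_j,m)=1 .
\end{equation}
B\"ahni \cite[Theorem~1.1]{B} proved that $\Sigma/\Z_m$ has a noncontractible periodic Reeb orbit when $m$ is even. An irrational ellipsoid has exactly $n$ simple ones, and it is natural to ask for $n$ in general.

We call a periodic Reeb orbit on $\Sigma$ \bld{symmetric} if its image is invariant under $\varphi$. Simple symmetric orbits correspond to the simple orbits of $\Sigma/\Z_m$ whose class generates the fundamental group. Write $\mu_{\CZ}$ for the lower semicontinuous Conley--Zehnder index, and $\mu(\Sigma)$ for its infimum over all symmetric periodic orbits, simple or not. Recall that $\Sigma$ is \bld{dynamically convex} if $\mu_{\CZ}\ge n+1$ for all periodic orbits. Strictly convex hypersurfaces have this property \cite{HWZ}.

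\begin{theorem}[Multiplicity]\label{thm:main}
For every $n\ge2$ there is an explicit number $p_0(n)$ with the following property. Suppose that $m$ has two distinct prime factors larger than $p_0(n)$, and let $\Sigma\subseteq\C^n$ be a star-shaped hypersurface invariant under a rotation \eqref{eq:rotation}. Then $\Sigma/\Z_m$ has infinitely many simple noncontractible periodic Reeb orbits, or $\Sigma$ has at least
\[
\min\{n,\ \mu(\Sigma)-1\}
\]
simple symmetric periodic Reeb orbits. In particular, if $\Sigma$ is dynamically convex, then $\Sigma/\Z_m$ has at least $n$ simple noncontractible periodic Reeb orbits.
\end{theorem}

The orders $m$ covered by Theorem~\ref{thm:main} have natural density one. Our second result removes every restriction on the action from the existence theorem. We denote the Reeb flow by $\phi^t$.

\begin{theorem}[Existence]\label{thm:existence}
Let $\varphi$ be any strict contactomorphism of a star-shaped hypersurface $\Sigma\subseteq\C^n$, $n\geq 2$. Then $\phi^t(x)=\varphi(x)$ for some $x\in\Sigma$ and $t\in\R$. Consequently, if a finite group acts freely on $\Sigma$ by strict contactomorphisms, then every nontrivial free homotopy class of the quotient contains a periodic Reeb orbit.
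\end{theorem}

The closest earlier results are the following two.

\begin{theorem}[{Abreu--Liu--Macarini, \cite[Theorems~1.1 and~1.2]{ALM}}]\label{thm:alm}
A star-shaped hypersurface invariant under \eqref{eq:rotation} has a symmetric periodic orbit. If it is dynamically convex, then it has two simple ones.
\end{theorem}

Theorem~\ref{thm:alm} extends work of Girardi \cite{Gi}, Wang \cite{W}, Zhang \cite{Z}, Liu--Zhang \cite{LZ} and B\"ahni. The question whether there are $n$ symmetric orbits is posed in \cite{ALM}. It has an affirmative answer for equal weights under pinching conditions \cite{Gi,AM}. Theorem~\ref{thm:alm} holds for all $m$, whereas Theorem~\ref{thm:main} gives the optimal number of noncontractible orbits for almost all $m$.

\begin{theorem}[{\c{C}ineli--Ginzburg--G\"urel, \cite[Theorem~A]{CGG}}]\label{thm:cgg}
A dynamically convex star-shaped hypersurface in $\C^n$ has at least $n$ simple periodic Reeb orbits.
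\end{theorem}

The proof of Theorem~\ref{thm:cgg} studies flows with finitely many simple periodic orbits in total. In our situation there may be infinitely many contractible ones, about which we know nothing. Dynamical convexity, however, is a condition on contractible orbits. We overcome this in two steps.

First, assuming finitely many noncontractible simple orbits, we show that the filtered homology in each generating class has rank one, as for an ellipsoid (Theorem~\ref{thm:perfect}). This is a twisted analogue of a theorem in \cite{CGG}, but it needs no index condition. As in Shelukhin's proof of the Hofer--Zehnder conjecture \cite{S}, we play a Smith-type inequality against a uniform bound on torsion. The torsion bound rests on the mechanism behind the quasimorphism property of Givental's nonlinear Maslov index \cite{G,GKPS}. Second, rank one determines the indices of many noncontractible iterates of a suitable orbit. An arithmetic argument then recovers the index of a contractible iterate. Related comparisons between index sequences and frequencies appear in \cite{CGG,CGG2}.

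In Theorem~\ref{thm:existence}, the map $\varphi$ need not be isotopic to the identity or extend smoothly to the filling. One of these is assumed in the Floer-theoretic approaches \cite{B,MN,U}. For contactomorphisms which are not strict, translated points need not exist \cite{C}.

Section~\ref{sec:dual} sets up a twisted dual action functional. Section~\ref{sec:perfect} proves the rank one statement. Theorems~\ref{thm:main} and~\ref{thm:existence} are proved in Section~\ref{sec:applications}, and Section~\ref{sec:further} says what remains open. Appendix~\ref{sec:sawtooth} contains the arithmetic.

\section{The Twisted Dual Action Functional}\label{sec:dual}

We use Clarke duality after adding a rotation, following \cite{E,V}. This reduces all our problems to finite-dimensional equivariant topology.

\subsection{Sublevel Sets}

Let $J$ be the complex structure of $\C^n$. The Hamiltonian vector field of $F$ is $J\nabla F$. Write $\Sigma=H^{-1}(1)$ with $H$ positively homogeneous of degree two. The flow $\phi^t$ of $H$ extends the Reeb flow of $\frac12\sum(x_jdy_j-y_jdx_j)$. After rescaling $\Sigma$ we may assume $\|H''\|\le\frac14$.

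Let $b>0$. A Hamiltonian $F_\tau$, $\tau\in[0,b]$, is \bld{admissible} if it is piecewise continuous in $\tau$, positively homogeneous of degree two with uniformly Lipschitz gradient, and if
\[
K_\tau(z):=\tfrac12|z|^2+F_\tau(e^{-J\tau}z)
\]
is uniformly strongly convex. Let $g$ be unitary, and suppose that $1$ is not an eigenvalue of $U:=e^{Jb}g$. For $u\in\E:=L^2([0,b],\C^n)$ let $Lu$ be the solution $z$ of $-J\dot z=u$, $z(b)=Uz(0)$. The operator $L$ is compact and self-adjoint. With $\bar u:=\int_0^bu$ we have
\begin{equation}\label{eq:area}
\langle Lu,u\rangle=\iint_{\tau'<\tau}\langle Ju(\tau'),u(\tau)\rangle\,d\tau'd\tau+\langle(U-1)^{-1}J\bar u,\bar u\rangle .
\end{equation}
In particular, if $u_1$ and $u_2$ are supported in consecutive intervals and $\bar u_2=0$, then $\langle Lu_1,u_2\rangle=0$.

\begin{definition}[Twisted Dual Action Functional]
With $K_\tau^*$ the Legendre transform of $K_\tau$, set
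\[
\Psi_F(u):=\int_0^bK_\tau^*(u)\,d\tau-\tfrac12\langle Lu,u\rangle,\qquad X(F):=\{u\in\E:\Psi_F(u)<0\}.
\]
\end{definition}

Critical points correspond, via $x=e^{-J\tau}Lu$, to solutions of $\dot x=J\nabla F_\tau(x)$ with $x(b)=gx(0)$. We call $F$ \bld{regular} if the only solution is zero. If $F\le F'$, then $X(F)\subseteq X(F')$.

Let $E\subseteq\E$ be spanned by the eigenvectors of $L$ with eigenvalue at least $\delta>0$. For small $\delta$, the functional $\Psi_F$ is strongly convex along $E^\perp$. Define
\[
\psi_F(v):=\min_{w\in E^\perp}\Psi_F(v+w),\qquad v\in E .
\]
The minimiser is unique and Lipschitz in $v$. So $\psi_F$ is homogeneous of degree two, has Lipschitz gradient, and has the same critical points as $\Psi_F$. Let $f_F$ be its restriction to the unit sphere of $E$.

\begin{lemma}[Reduction]\label{lem:reduction}
The following statements hold equivariantly for any compact Lie group of linear isometries preserving $L$ and the functionals involved.
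\begin{enumerate}[label=\textup{(\alph*)}]
\item $X(F)\simeq\{f_F<0\}$, compatibly with inclusions. If $F$ is regular, this has the homotopy type of a compact manifold with boundary.
\item Along an increasing affine family of regular Hamiltonians, the inclusions are homotopy equivalences.
\item If $F$ is smooth for $z\ne0$, then $\psi_F$ is smooth near each nonzero critical point $u$. Its Hessian has the same kernel and index as $(K^*_\tau)''(u)-L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Move linearly to the minimiser and then rescale. This gives the equivalence in (a). By Euler's identity, $F$ is regular exactly when $0$ is a regular value of $f_F$. The rest of (a), and (b), follow by flowing along an invariant vector field transverse to the zero level.

For (c), note that $u$ is continuous and nowhere zero. Near $u$, the equation for the minimiser is a smooth equation in $C^0\cap E^\perp$. Its linearisation is Fredholm of index zero, and injective by convexity. So the implicit function theorem applies, and the Hessian of $\psi_F$ is the Schur complement of a positive definite block.
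\end{proof}

From now until the end of Section~\ref{sec:multiplicity}, let $G\subseteq\langle\varphi\rangle$ be a subgroup of order $N=pq$, where $\varphi$ is the rotation \eqref{eq:rotation} and $p\ne q$ are odd primes. We assume that
\begin{equation}\label{eq:finite}
\Sigma/G\text{ has finitely many simple noncontractible periodic orbits.}
\end{equation}
An \bld{orbit} will be a periodic Reeb orbit of $\Sigma/G$, possibly iterated, up to time shift. It has period $a$ and \bld{class} $g\in G$ if its lifts satisfy $x(\tau+a)=gx(\tau)$.

We always take $g\ne1$ and $b/\pi$ irrational in the functional. For a step function $h\colon[0,b]\to[-2,2]$ the Hamiltonian $hH$ is admissible, and its regularity depends only on $\int h$. Set
\[
X_t=X_t^{g,b}:=X\bigl(\tfrac tbH\bigr),\qquad0\le t\le b .
\]
We call $t$ regular if it is not the period of an orbit of class $g$. For $F=0$ the functional is a nondegenerate Hermitian form. Thus $X_0$ is equivariantly homotopy equivalent to a linear sphere, whose dimension we write as $2d_0-1$.

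\begin{lemma}[Invariance]\label{lem:invariance}
For regular $h\le h'$, the $G$-homotopy type of the inclusion $X(hH)\subseteq X(h'H)$ depends only on $\int h$ and $\int h'$.
\end{lemma}

\begin{proof}
Join two such pairs by a segment. Two nearby pairs on it are both dominated by the pair of their pointwise maxima, whose integrals are only slightly larger. Now apply Lemma~\ref{lem:reduction}(b).
\end{proof}

Write $u=e^{J\tau}w$ and extend $w$ to $\R$ by $w(\tau+b)=gw(\tau)$. Then $G$ and the time shifts of $w$ act on $X_t^{g,b}$. The time shifts form a circle $\Sph^1$ which contains $g$ and hence has no fixed points. Directly from the definitions,
\begin{equation}\label{eq:fixed}
X_t^{g,b}\text{ is the fixed set of }w\mapsto g^{-1}w(\cdot+b)\text{ in }X_{lt}^{g^l,lb}.
\end{equation}

\subsection{The Bott Function}

Let $y$ be an orbit of period $a$ and class $g$ with lift $x$, and put $A:=H''(x)$. For $\theta\in\R/\Z$ let $D_\theta$ be the self-adjoint operator $-J\partial_\tau$ on functions with values in $\C^n\otimes_\R\C$ satisfying $\xi(\tau+a)=e^{2\pi i\theta}g\xi(\tau)$.

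\begin{definition}[{Bott Function, cf.\ \cite{Bo,L}}]
Let $\Lambda_y(\theta)$ be the net number of eigenvalues of $D_\theta-\sigma A$ which pass from $[0,\infty)$ to $(-\infty,0)$ as $\sigma$ goes from $0$ to $1$. Set $\ind(y):=\Lambda_y(0)$.
\end{definition}

The function $\Lambda_y$ is even. It is locally constant away from the at most $4n$ points where $e^{2\pi i\theta}$ is an eigenvalue of $g^{-1}$ or of $g^{-1}D\phi^a$. Decomposing under the shift by $a$ gives Bott's formula
\begin{equation}\label{eq:bott}
\ind(y^l)=\sum_{k\bmod l}\Lambda_y(k/l).
\end{equation}

If $g\ne1$ and $a<b$, then the Morse index of $y$ for the dual functional is
\begin{equation}\label{eq:morse}
2d_0+\ind(y).
\end{equation}
To see this, reparametrise over $[0,b]$ and put $h=a/b$. The Hessian is then conjugate to $(1+hA)^{-1}-(D_0+1)^{-1}$. Its index is the number of eigenvalues which become negative along the decreasing segment from $D_0+1$ to $D_0-hA$. For $A=0$ this number is $2d_0$.

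If $y$ is contractible, then the spectral flow description of the Conley--Zehnder index \cite{L} reads
\begin{equation}\label{eq:cz}
\ind(y)=\mu_{\CZ}(y)+n-1 .
\end{equation}
Here $\mu_{\CZ}(y)-1$ is the lower semicontinuous index of the full linearised flow, which is the sum of the transverse one and the identity on a plane.

Let $S^\pm(\theta)\ge0$ be the number of zero eigenvalues of $D_\theta-A$ which become negative when $\theta$ is slightly increased, respectively decreased. Define $S_0^\pm(\theta)$ in the same way for $D_\theta$. Then
\begin{equation}\label{eq:jumps}
\Lambda_y(\theta\pm)-\Lambda_y(\theta)=S^\pm(\theta)-S_0^\pm(\theta).
\end{equation}
For a step function $\Lambda$, we write $\overline\Lambda$ for the mean of its two one-sided limits.

\begin{lemma}\label{lem:splitting}
If the class of $y$ generates $G$, then
\[
\sum_{k\bmod N}\overline\Lambda_y(k/N)\ \ge\ \mu_{\CZ}(y^N)+\frac12\sum_{k\bmod N}\bigl|S^+(k/N)-S^-(k/N)\bigr| .
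\]
\end{lemma}

\begin{proof}
The operator $D_\theta$ is conjugate to $D_0-\frac{2\pi\theta}{a}iJ$. Its kernels at the points $k/N$ have total dimension $2n$, and its eigenvalues cross zero with nonzero speed. Hence $\sum_k(S_0^++S_0^-)(k/N)=2n$. By \eqref{eq:bott}, \eqref{eq:cz} and \eqref{eq:jumps}, the left side equals
\[
\mu_{\CZ}(y^N)-1+\frac12\sum_{k\bmod N}(S^++S^-)(k/N).
\]
The kernel of $D_0-A$ contains $x$ and $\dot x$. The form $iJ$ is indefinite on their span, since $\langle Jx,\dot x\rangle=2$. First-order perturbation theory and evenness give $S^+(0)=S^-(0)\ge1$, and the claim follows.
\end{proof}

\subsection{Local Homology}

The functions $f_t:=f_{tH/b}$ satisfy $\partial_tf_t<0$. So the equation $f_{\vartheta(v)}(v)=0$ defines a proper function $\vartheta\colon\{f_b<0<f_0\}\to(0,b)$ with locally Lipschitz gradient. Its critical points at level $t$ correspond to the orbits of period $t$ and class $g$. By \eqref{eq:finite}, they form isolated circles. Near them $\vartheta$ is smooth, and its Hessian is a positive multiple of that of $f_t$.

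\begin{definition}[Local Homology]
Let $y$ be an orbit of class $g\ne1$ and period $a<b$, and let $O_y\subseteq\E$ be the set of nonzero critical points belonging to it. For coefficients in a field, set
\[
C_*(y):=\Ho_{*+2d_0}(X_a\cup O_y,X_a).
\]
Let $\overline C_*(y)$ be the corresponding rational $\Sph^1$-equivariant homology.
\end{definition}

By Morse theory for $\vartheta$ \cite{Ch,GM}, these spaces are finite-dimensional, and
\[
\Ho_{*+2d_0}(X_{a+\epsilon},X_{a-\epsilon})\cong\bigoplus_{y\text{ of period }a}C_*(y).
\]
The same holds equivariantly. The isotropy groups are finite, so the generator of $\Ho^2(B\Sph^1;\Q)$ acts trivially on $\overline C_*(y)$. Therefore $C_*(y;\Q)\cong\overline C_*(y)\oplus\overline C_{*-1}(y)$, and $C_*(y;\Q)$ determines $\overline C_*(y)$.

\begin{lemma}
The graded space $C_*(y)$ does not depend on $b$.
\end{lemma}

\begin{proof}
Let $b<b'$ and extend $h=a/b$ by zero to $[0,b']$. Split $u=(u_1,u_2)$ at time $b$. The functional is quadratic in $u_2$, with a quadratic part $Q$ which does not depend on $h$. The form $Q$ is nondegenerate, because its kernel corresponds to the fixed vectors of $e^{Jb}g$. At the critical value of $u_2$, the path $z=Lu$ satisfies $z(b)=e^{Jb}gz(0)$. Completing the square therefore turns the functional into the direct sum of the old one and $Q$. This shifts both the local homology and $2d_0$ by the index of $Q$.

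Now deform $h$ linearly to the constant $a/b'$. At each stage define $\vartheta$ by adding constants to $h$. The critical circles are only reparametrised and remain isolated. So their critical groups do not change, by homotopy invariance \cite{Ch}.
\end{proof}

For an orbit $y$ of period $a$ and class $g$, let $\mathcal R(y)$ consist of the number $2$ and the orders greater than $1$ of the roots of unity among the eigenvalues of $g^{-1}D\phi^a$. This set has at most $n$ elements.

\begin{lemma}[{Iteration, cf.\ \cite{GM}}]\label{lem:iteration}
Let $d\mid k$ with $y^k$ noncontractible. Suppose that each element of $\mathcal R(y)$ which divides $k$ also divides $d$. Then $e:=\ind(y^k)-\ind(y^d)$ is even, and $C_*(y^k)\cong C_{*-e}(y^d)$.
\end{lemma}

\begin{proof}
The Hessians at $y^k$ and $y^d$ have the same nullity. So the kernel at $y^k$ is fixed by the cyclic group $Z$ of order $k/d$ from \eqref{eq:fixed}. By the equivariant splitting lemma, the local pair of $y^k$ is the Thom pair of a vector bundle over the local pair of $y^d$. Its fibre $V$ is the complement of the $Z$-fixed part in the negative space.

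The multiplicities of $y^k$ and $y^d$ have the same parity. Hence a generator of the isotropy group of $y^k$ has no eigenvalue $\pm1$ on $V$. So the bundle is complex, and the claim follows from the Thom isomorphism and \eqref{eq:morse}.
\end{proof}

\section{Flows with Finitely Many Noncontractible Orbits}\label{sec:perfect}

We first bound the homology and the equivariant torsion of $X_t^{g,b}$, uniformly in $t$ and $b$. We then show that the torsion would grow without bound unless it vanishes for generating classes on long intervals of periods.

\subsection{Uniform Bounds}

\begin{lemma}[Vanishing]\label{lem:vanishing}
There is a constant $c_0$, depending only on $H$, such that $X_{t'}\subseteq X_t$ is null-homotopic whenever $t',t\in[0,b]$ are regular and $t-t'\ge c_0$.
\end{lemma}

\begin{proof}
Choose $c>0$ with $H\ge\frac c2|z|^2$, and put $c_0:=6\pi/c$. Let $F$ equal $\frac{2t'}bH$ on $[0,b/2]$ and zero on $[b/2,b]$. Obtain $F'$ by adding $\frac{6\pi}b|z|^2$ on the second half. Adding $\frac{2(t-t')}bH$ there instead gives a larger Hamiltonian. By Lemma~\ref{lem:invariance} it therefore suffices to contract $X(F)$ in $X(F')$.

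Split $u=(u_1,u_2)$ at time $b/2$. Let $Q$ and $Q'$ be the quadratic forms $\Psi_F(0,\cdot)$ and $\Psi_{F'}(0,\cdot)$. On $\{\bar u_2=0\}$, both are diagonal in the modes $e^{4\pi Jj\tau/b}\C^n$, $j\ne0$. The form $Q$ is positive except for $0<j\le b/4\pi$, and $Q'$ is negative for $0<j<b/4\pi+3$.

Let $W$ be the $Q$-orthogonal complement of the $Q$-positive modes in the space of all $u_2$. Then $\dim W=2n(\lfloor b/4\pi\rfloor+1)$. By \eqref{eq:area}, shrinking the positive modes deforms $X(F)$ into $\{u_2\in W\}$. Counting dimensions, we find $v$ supported in the second half with $\bar v=0$ and $Q'(v)<0$ which is $Q'$-orthogonal to $W$. For $u\in X(F)$ with $u_2\in W$ and for $\sigma\in[0,1]$,
\[
\Psi_{F'}((1-\sigma)u+\sigma v)=(1-\sigma)^2\Psi_{F'}(u)+\sigma^2Q'(v)<0 .\qedhere
\]
\end{proof}

Let $P\subseteq G$ be the subgroup of order $p$. It acts freely on $\E\setminus\{0\}$. Unless stated otherwise, cohomology in this section has coefficients in $\F_p$. Let $\alpha$ generate $\Ho^2(BP)$, so that $\Ho^*(BP)$ is free of rank two over $\F_p[\alpha]$.

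\begin{definition}[Torsion]
For a regular sublevel set $X$ with symmetry group $K$, put
\[
\mathcal T_K(X):=\ker\bigl(\Ho^*_K(\E,X)\to\Ho^*(BK)\bigr),\qquad\beta(X):=\dim\mathcal T_P(X).
\]
\end{definition}

The space $\mathcal T_P(X)$ is a quotient of $\Ho^{*-1}(X/P)$. So it is finite-dimensional and equals the $\alpha$-torsion of $\Ho_P^*(\E,X)$. For multiplication by $\alpha$ on $\Ho_P^*(\E,X)$, the Gysin and Wang sequences give
\begin{equation}\label{eq:gysin}
\dim\ker\alpha+\dim\coker\alpha=\dim\Ho^*\bigl(\Sph^1\times_P(\E,X)\bigr)\le2\dim\Ho^*(\E,X).
\end{equation}
Equality holds if $P$ acts trivially on $\Ho^*(\E,X)$.

\begin{lemma}[Torsion Bound]\label{lem:torsion}
For regular $t$ we have $\alpha^{n+1}\mathcal T_P(X_t)=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Running the flow backwards.} Choose $b'\in2\pi\Z$ with $b'\ge b$. Let $h=t/b$ on $[0,b]$ and $h=-t/b'$ on $[b,b+b']$. The matrix $U$ is unchanged. Since $\int h=0$, the set $X(hH)$ is equivariantly a linear sphere, and so $\mathcal T_P(X(hH))=0$.

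Split $u=(u_1,u_2)$ at time $b$. On the subspace $\E\times\E_2:=\{\bar u_2=0\}$, the functional is a sum $\Psi_1(u_1)+\Psi_2(u_2)$ by \eqref{eq:area}. Here $\{\Psi_1<0\}=X_t$. Put $Y:=\{\Psi_2<0\}$ and $Z:=\{\Psi_1+\Psi_2<0\}$.

The normal representation of this subspace is $\C^n$. So the Gysin map followed by restriction is a nonzero multiple of $\alpha^n$ on $\Ho_P^*(\E\times\E_2,Z)$. It factors through a torsion-free module. Hence $\alpha^n$ kills the torsion of $\Ho_P^*(\E\times\E_2,Z)$.

By scaling, $Z\cap\{\Psi_1<0\}$ retracts to $X_t$ and $Z\cap\{\Psi_2<0\}$ retracts to $Y$. These two sets cover $Z$ and meet in $X_t\times Y$. The Mayer--Vietoris sequence therefore gives
\[
\Ho_P^*(\E\times\E_2,Z)\cong\Ho_P^*\bigl((\E,X_t)\times(\E_2,Y)\bigr).
\]

\emph{Step 2: Removing the second factor.} The set $Y$ maps equivariantly to a finite-dimensional free sphere. So there is a least $k\ge1$ with $\alpha^k=0$ in $\Ho^*(Y/P)$. Choose $\xi\in\Ho_P^{2k}(\E_2,Y)$ which maps to $\alpha^k$.

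We claim that there is an equivariant augmentation-preserving chain map from the cellular chains of the free sphere $\Sph^{2k-3}$ to the chains of $Y$. For $k=1$ the sphere is empty. For $k\ge2$, the class $\alpha^{k-1}$ is a Bockstein and is nonzero on $Y/P$. So some cycle of $Y/P$ maps nontrivially to $\Ho_{2k-3}(BP)$. Lift it to a chain $c_{2k-3}$ of $Y$, and let $\gamma$ generate $P$. Since the chain groups are free modules, we can solve successively
\[
\partial c_j=(1-\gamma)c_{j-1}\quad(j\text{ odd}),\qquad\partial c_j=(1+\gamma+\dots+\gamma^{p-1})c_{j-1}\quad(j\text{ even}).
\]
This defines a chain map. Its composition with the classifying map is determined up to homotopy by the augmentation of $c_0$, which is therefore nonzero. Rescaling proves the claim.

Pulling back along this chain map and using the Thom isomorphism, we obtain an $\alpha$-linear map
\[
\Ho_P^*\bigl((\E,X_t)\times(\E_2,Y)\bigr)\to\Ho_P^{*-2k+2}(\E,X_t).
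\]
It sends $\zeta\times\xi$ to a fixed nonzero multiple of $\alpha\zeta$. If $\zeta$ is torsion, then $\alpha^n(\zeta\times\xi)=0$ by Step~1. Hence $\alpha^{n+1}\zeta=0$.
\end{proof}

\begin{corollary}\label{cor:bounded}
The numbers $\beta(X_t^{g,b})$ are bounded, uniformly in $g\ne1$, in $b$, and in regular $t\le b$.
\end{corollary}

\begin{proof}
By \eqref{eq:finite} and Lemma~\ref{lem:iteration}, the dimensions of the spaces $C_*(y)$ are bounded. So is the number of noncontractible orbits with period in an interval of length $c_0+1$. Lemma~\ref{lem:vanishing} then bounds $\dim\Ho^*(\E,X_t)$; for $t\le c_0+1$ we compare with the sphere $X_0$ instead. Finally, $\beta\le(n+1)\dim\ker\alpha$ by Lemma~\ref{lem:torsion}, and \eqref{eq:gysin} applies.
\end{proof}

\subsection{A Smith Inequality for the Torsion}

\begin{lemma}\label{lem:smith}
If $g$ has order $q$ and $t$ is regular, then
\[
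\beta\bigl(X_t^{g,b}\bigr)\ge\sum_{g'\in G,\ (g')^p=g}\beta\bigl(X_{t/p}^{g',b/p}\bigr).
\]
\end{lemma}

\begin{proof}
The group $T:=(\R/qb\Z)\times P$ acts on $X:=X_t^{g,b}$. It has $p$ subgroups $C\ne P$ of order $p$. By \eqref{eq:fixed}, their fixed sets $X^C$ are the spaces on the right.

Let $\eta\in\Ho^2(BT)$ be the generator coming from the circle, and put $M:=\Ho_T^*(\E,X)$ and $\mathcal T:=\mathcal T_T(X)$. These are finitely generated graded modules over $\F_p[\alpha,\eta]$. The Gysin sequence embeds $M/\eta M$ in $\Ho_P^*(\E,X)$. Since $M/\mathcal T\subseteq\Ho^*(BT)$ has no $\eta$-torsion, we have $\mathcal T\cap\eta M=\eta\mathcal T$. Thus
\begin{equation}\label{eq:fibre}
\beta(X)\ge\dim\mathcal T/\eta\mathcal T\ge\dim_{\F_p(\eta)}\mathcal T\otimes_{\F_p[\eta]}\F_p(\eta).
\end{equation}

Let $\ell_C=\alpha-a_C\eta$ be the linear form which vanishes on $BC$. The numbers $a_C$ are distinct. An isotropy group of $X$ meets $P$ trivially, so it embeds in the circle and contains at most one $C$. Hence one of the $\ell_C$ vanishes on its classifying space. It follows that $\prod_C\ell_C$ is nilpotent on $\Ho_T^*(X)$ and on $\mathcal T$.

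So $\mathcal T\otimes\F_p(\eta)$ is the direct sum of its localisations at the ideals $(\ell_C)$. By the localisation theorem \cite[Chapter~III]{tD}, restriction to $X^C$ becomes an isomorphism after localising at $(\ell_C)$. Therefore
\[
\mathcal T\otimes\F_p(\eta)\cong\bigoplus_C\mathcal T_T(X^C)\otimes\F_p(\eta).
\]

The Leray--Hirsch theorem for the circle bundle $B(P\times C)\to BT$ shows that $\mathcal T_{P\times C}(X^C)$ is the sum of two copies of $\mathcal T_T(X^C)$. By the K\"unneth formula it also equals $\mathcal T_P(X^C)\otimes\Ho^*(BC)$, which has rank $2\beta(X^C)$ over $\F_p[\eta]$. So the right side of \eqref{eq:fibre} equals $\sum_C\beta(X^C)$.
\end{proof}

\subsection{Homology in a Generating Class}

An orbit $y$ is \bld{visible} if its class generates $G$ and $\overline C_*(y)\ne0$.

\begin{theorem}[Rank One]\label{thm:perfect}
Assume \eqref{eq:finite} and let $g$ generate $G$. There are visible orbits of class $g$, and they have distinct periods. For each such orbit $y$, the space $\overline C_*(y)$ is one-dimensional. Its degree is twice the number of visible orbits of class $g$ with smaller period.
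\end{theorem}

\begin{proof}
\emph{Step 1: There are arbitrarily long intervals on which $X_t^{g',b}$ is a rational homology sphere for all regular $t$, where $b$ and the generator $g'$ may depend on the interval.}
By Corollary~\ref{cor:bounded}, $\beta$ attains a maximum among the regular sublevel sets with class of order $q$. Say it does so at $X_t^{g_0,b_0}$ for all $t$ in an interval $I$.

Among the $p$-th roots of an element of order $q$, one has order $q$ and the others generate $G$. Lemma~\ref{lem:smith} shows inductively that the maximum is also attained for the class $g_0^{p^j}$, the length $p^jb_0$ and all regular $t\in p^jI$. One more application gives $\beta(X_t^{g',p^jb_0})=0$ for regular $t\in p^jI$, where $g'$ is a generator with $(g')^p=g_0^{p^{j+1}}$.

For such a set $X$, the module $\Ho_P^*(\E,X)$ is a submodule of finite codimension in $\Ho^*(BP)$. So the left side of \eqref{eq:gysin} equals $2$. Moreover $P$ acts through the circle of time shifts, hence trivially on cohomology. Thus $\dim\Ho^*(\E,X)=1$. The same holds over $\Q$ by universal coefficients.

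\emph{Step 2: If the class of $y$ generates $G$, then $\overline C_*(y)$ lives in even degrees.}
From now on we use rational coefficients. A homology sphere with a fixed-point-free circle action has equivariant cohomology $\Q[\eta]/(\eta^d)$. Restriction maps between such rings are onto, so the relative groups live in even degrees. This proves the claim for the orbits of class $g'$ with period inside one of the intervals of Step~1.

In general $y=x^k$, where $x$ is simple, its class generates $G$, and $k$ is coprime to $N$. By the Chinese remainder theorem, a sufficiently long interval contains the period of an iterate $x^{k'}$ of class $g'$ such that $k$ and $k'$ are divisible by the same elements of $\mathcal R(x)$. Now apply Lemma~\ref{lem:iteration}.

\emph{Step 3: We prove the theorem.}
Take $b$ large. By Step~2, all the groups $\Ho^*_{\Sph^1}(X_t^{g,b})$ live in even degrees, and the restriction maps between them are onto. By the Gysin sequence, the even part of $\Ho^*(X_t)$ is the quotient of $\Ho^*_{\Sph^1}(X_t)$ by $\eta$. So restriction is onto on these even parts as well. By Lemma~\ref{lem:vanishing}, they consist only of the constants.

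Hence $\Ho^*_{\Sph^1}(X_t)=\Q[\eta]/(\eta^{d(t)})$, with $d(0)=d_0$. Lemma~\ref{lem:vanishing} also shows that $d$ is not constant. At a critical level $a$, the relative cohomology is $(\eta^{d(a-)})/(\eta^{d(a+)})$. It is killed by $\eta$, so its dimension is at most one. If it is nonzero, it lies in degree $2d(a-)$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Multiplicity of Noncontractible Periodic Reeb Orbits}\label{sec:multiplicity}

We define
\[
r:=n+2,\qquad M:=n2^{n+2},\qquad p_1:=3^rM,\qquad p_0(n):=(8p_1)^{n(2^rM+1)}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Sigma/\Z_m$ has finitely many simple noncontractible periodic orbits. Let $p,q>p_0(n)$ be distinct prime factors of $m$, and let $G$ have order $N=pq$. Only finitely many simple periodic orbits of $\Sigma$ have a nontrivial stabiliser, so \eqref{eq:finite} holds.

Let $x_1,\dots,x_s$ be the simple orbits of $\Sigma/G$ which have a visible iterate, and let $a_j$ be their periods. The rotation $\varphi$ preserves class, period and local homology. By Theorem~\ref{thm:perfect}, it therefore fixes every visible orbit. So the $x_j$ lift to $s$ distinct simple symmetric orbits on $\Sigma$.

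Assume $s<n$. It suffices to find a visible orbit $y$ with $\mu_{\CZ}(y^N)\le s+1$.

\medskip
\emph{Step 1: A model for the Bott function.}
By Lemma~\ref{lem:iteration}, for $k$ coprime to $N$ the number $\dim\overline C_*(x_j^k)\in\{0,1\}$ depends only on which elements of $\mathcal R(x_j)$ divide $k$. By inclusion and exclusion,
\[
\dim\overline C_*(x_j^k)=\sum_{d\mid k}m_{j,d}.
\]
Here the $m_{j,d}$ are integers indexed by $d$ coprime to $N$, and for each $j$ at most $2^n$ of them are nonzero. Taking $k$ divisible by all these $d$ gives
\begin{equation}\label{eq:total}
\sum_{j,d}m_{j,d}\le s .
\end{equation}

Let $a$ be the least period of a visible orbit, and let $y_1,\dots,y_w$ be the visible orbits of this period. Their classes $g_1,\dots,g_w$ are distinct, and $w\le s$. If $m_{j,d}\ne0$, then $\nu_{j,d}:=a/(da_j)\le1$. The nonzero terms with $\nu_{j,d}=1$ correspond to $y_1,\dots,y_w$ and have $m_{j,d}=1$.

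Let $\widehat G:=\Hom(G,\R/\Z)$. To a generator of $G$ we associate the character which takes the value $1/N$ on it. Let $\chi_{j,d}$ be the character associated with the class of $x_j^d$, and $\chi_i$ the one associated with $g_i$. For $i\le w$ consider the arcs and the step function
\[
I_{j,d}:=\Bigl(-\chi_{j,d}(g_i),\ -\chi_{j,d}(g_i)+\frac{\nu_{j,d}}N\Bigr)\subseteq\R/\Z,\qquad
\Gamma_i:=\sum_{j,d}m_{j,d}\bigl(1_{I_{j,d}}+1_{-I_{j,d}}\bigr).
\]

Let $l$ be coprime to $N$. The orbit $x_j^{dk}$ has class $g_i^l$ exactly when $k/N\equiv l\chi_{j,d}(g_i)$ modulo $1$. Such orbits of period less than $la$ correspond to the points of $\frac1l\Z/\Z$ in $I_{j,d}$. Period equal to $la$ corresponds to the right endpoint, and the left endpoint is not in $\frac1l\Z/\Z$. So if $V_<$ and $V_=$ count the visible orbits of class $g_i^l$ with period less than and equal to $la$, then
\begin{equation}\label{eq:model}
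\sum_{k\bmod l}\overline\Gamma_i(k/l)=2V_<+V_= .
\end{equation}

\emph{Step 2: Comparison with the Bott function.}
Let $Q$ be the squarefree number whose prime factors are $p$, $q$, and one prime factor of each element of $\mathcal R(y_i)$. It has at most $r$ prime factors. Let $l$ be coprime to $Q$.

The space $\overline C_*(y_i)$ lies in degree zero. By Lemma~\ref{lem:iteration} and \eqref{eq:bott}, the orbit $y_i^l$ is visible, in degree $\sum_{k=1}^{l-1}\Lambda_{y_i}(k/l)$. By Theorem~\ref{thm:perfect}, this degree equals $2V_<$, and $V_==1$. Moreover $\Lambda_{y_i}$ is continuous at each $k/l\ne0$. With \eqref{eq:model} we obtain
\[
\sum_{k\bmod l}\bigl(\overline\Lambda_{y_i}-\overline\Gamma_i\bigr)(k/l)=\overline\Lambda_{y_i}(0)-1,
\]
which does not depend on $l$.

The even step function $\Lambda_{y_i}-\Gamma_i$ has at most $4n+4s2^n\le M$ jumps. So Lemma~\ref{lem:sawtooth} applies to it. Since $p,q>p_1$, part (a) of that lemma holds for $l=N$. Each arc $I_{j,d}$ starts at a multiple of $1/N$ and reaches the next one only if $\nu_{j,d}=1$. Thus
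\begin{equation}\label{eq:contractible}
\sum_{k\bmod N}\overline\Lambda_{y_i}(k/N)=\sum_{k\bmod N}\overline\Gamma_i(k/N)=\sum_{j,d}m_{j,d}+w\le s+w .
\end{equation}
If $w=1$, then Lemma~\ref{lem:splitting} finishes the proof. In general we must show that some $y_i^N$ is sufficiently degenerate.

\medskip
\emph{Step 3: Several shortest orbits.}
For each $i$, identify $\widehat G$ with $\frac1N\Z/\Z$ by evaluation at $g_i$. Let $f_i$ be the resulting function on $\widehat G$ given by the jumps of $\Lambda_{y_i}-\Gamma_i$. By Lemma~\ref{lem:sawtooth}(b), $f_i$ is a linear combination of at most $2^rM$ differences $\delta_{\ell\chi}-\delta_\chi$ with primes $\ell\le p_1$. Let $\mathcal Z\subseteq\widehat G$ consist of all these $\chi$, for all $i$, together with $\chi_1,\dots,\chi_w$. It has at most $n(2^rM+1)$ elements.

By the pigeonhole principle, some homomorphism $\widehat G\to\R/\Z$ of order $p$ maps $\mathcal Z$ into $(-\frac1{8p_1},\frac1{8p_1})$. The same holds for $q$. The sum $\iota$ of these two homomorphisms is injective and maps $\mathcal Z$ into $(-\frac1{4p_1},\frac1{4p_1})$.

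Let $\epsilon(\chi)\in\{0,\pm1\}$ be the sign of the representative of $\iota(\chi)$ in $(-\frac12,\frac12)$. Then $\epsilon$ is odd, and $\epsilon(\ell\chi)=\epsilon(\chi)$ for $\chi\in\mathcal Z$ and $\ell\le p_1$. Hence
\[
\sum_{\chi\in\widehat G}\epsilon(\chi)f_i(\chi)=0 .
\]

We expand this equation using \eqref{eq:jumps}. The jump $S_0^+-S_0^-$ at $\chi$ is the signature of $iJ$ on the isotypic component of $-\chi$ in $\C^n\otimes_\R\C$, so it is the same for all the orbits $y_i$. The left endpoints of the arcs lie at $-\chi_{j,d}$, again independently of $i$. The right endpoints in $\widehat G$ lie at $\chi_i-\chi_{i'}$ for $i'\le w$. Writing $S_i^\pm$ for the numbers $S^\pm$ of $y_i$, we get
\[
\sum_{\chi\in\widehat G}\epsilon(\chi)\bigl(S_i^+-S_i^-\bigr)(\chi)=c-2\sum_{i'=1}^w\epsilon(\chi_i-\chi_{i'}),
\]
with $c$ independent of $i$.

The sum on the right equals $w-1$ when $\iota(\chi_i)$ is largest, and $1-w$ when it is smallest. For one of these two choices of $i$, we therefore have $\sum_\chi|S_i^+-S_i^-|(\chi)\ge2(w-1)$. Lemma~\ref{lem:splitting} and \eqref{eq:contractible} give
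\[
\mu_{\CZ}(y_i^N)+w-1\le s+w .
\]
Thus $\mu(\Sigma)\le s+1$, as required.
\end{proof}

\subsection{Existence of Invariant Reeb Orbits}

In this section we use the dual functional with $g=\id$, in any dimension, and we drop assumption \eqref{eq:finite}. A homogeneous Hamiltonian with uniformly Lipschitz gradient becomes admissible when it is slowed down to a long interval $[0,b]$ with $b\notin2\pi\Z$.

\begin{lemma}\label{lem:degree}
Let $F$ be admissible, regular, and smooth for $z\ne0$, with time-$b$ map $\Phi$. If the Brouwer degree of $\id-\Phi$ at the origin is odd, then $X(F)$ is not contractible.
\end{lemma}

\begin{proof}
The gradient of $\psi_F$ points into the unit ball exactly on $\{f_F<0\}$. By the Poincar\'e--Hopf formula, its degree is $1-\chi(X(F))$.

For a vector $v\ne0$ consider $\Psi_F(u)-\langle\bar u,v\rangle$. Its critical points correspond, via $z=Lu+v$, to the solutions of $\Phi(x)-x=(U^{-1}-1)v$. For generic $v$, these are nondegenerate and their number is odd. The reduction of Lemma~\ref{lem:reduction} applies unchanged, and the new reduced gradient differs from $\nabla\psi_F$ by a bounded map. Hence $\nabla\psi_F$ has odd degree, and $\chi(X(F))$ is even.
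\end{proof}

The next proof uses Whitehead's trick of writing $\varphi^{-1}\times\varphi$ as a commutator. This map is not smooth, so we have to cut it off and control the error.

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Extend $\varphi$ to a positively homogeneous map of degree one on $\C^n$. It preserves $H$ and is a symplectomorphism away from the origin. Suppose that $\phi^t(z)\ne\varphi(z)$ for all $z\ne0$ and all $t\in\R$.

\medskip
\emph{Step 1: A Hamiltonian isotopy of $\C^n\times\C^n$.}
Write $\zeta=(z,w)$ and $\Theta:=\varphi\times\id$. The flow of $B(z,w):=\langle Jz,w\rangle$ is
\[
R_\sigma(z,w)=(z\cos\sigma+w\sin\sigma,\ w\cos\sigma-z\sin\sigma),
\]
and $R_{-\pi/2}\Theta R_{\pi/2}\Theta^{-1}=\varphi^{-1}\times\varphi$.

Let $\kappa$ be a smooth cutoff function which is $0$ near $0$ and $1$ on $[1,\infty]$. For $0<\delta<1$ let $R^\delta_\sigma$ be the flow of $B_\delta:=\kappa\bigl(|z|/(\delta|w|)\bigr)B$. Then $|\nabla B_\delta|\le c|\zeta|$ everywhere, and $|\nabla_wB_\delta|\le c\delta|w|$ on the cone $\{|z|\le\delta|w|\}$. Here $c$ does not depend on $\delta$. The isotopy
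\[
\Phi^\delta_\sigma:=R_{-\sigma}\Theta R^\delta_\sigma\Theta^{-1},\qquad0\le\sigma\le\pi/2,
\]
is generated by $F_\sigma:=-B+B_\delta\circ\Theta^{-1}\circ R_\sigma$. This Hamiltonian is homogeneous. It is smooth away from the origin, because $B_\delta$ vanishes near $\{z=0,\ w\ne0\}$. Put $\Phi^\delta:=\Phi^\delta_{\pi/2}$.

\medskip
\emph{Step 2: Given $T>0$, for small $\delta$ there is no solution of}
\begin{equation}\label{eq:nofixed}
\zeta=\rho\,(\phi^t\times\phi^t)\bigl(\Phi^\delta(\zeta)\bigr),\qquad|\zeta|=1,\quad\rho\in[0,1],\quad t\in[0,T].
\end{equation}
Otherwise take solutions with $\delta\to0$. Pass to a subsequence along which $\zeta$, $\rho$, $t$ and $\Phi^\delta(\zeta)$ converge, and call the last limit $\zeta'$. We claim that in the limit $\zeta'=(\varphi^{-1}\times\varphi)(\zeta)$. This is clear if the $R^\delta$-trajectories of $\Theta^{-1}\zeta$ avoid the cone, so suppose that they meet it.

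Along $R_\sigma$, the quotient $|z|^2/|\zeta|^2$ has the form $\frac12+A\cos(2\sigma+\sigma_0)$. So an excursion out of the cone lasts longer than $\pi/2$. Hence each trajectory lies in the cone during a single time interval, and there $w$ changes by $O(\delta)$. In the limit it starts at $R_{-\sigma_1}(0,v)$ and ends at $R_{\sigma_2}(0,v)$, for some $v\ne0$ and $\sigma_1,\sigma_2\in[0,\pi/2]$. Therefore
\[
\zeta=\bigl(\varphi(-v)\sin\sigma_1,\ v\cos\sigma_1\bigr),\qquad\zeta'=\bigl(-v\cos\sigma_2,\ \varphi(v)\sin\sigma_2\bigr).
\]
Applying $H$ to the two components of \eqref{eq:nofixed} gives $\sin\sigma_1=\rho\cos\sigma_2$ and $\cos\sigma_1=\rho\sin\sigma_2$. So $\rho=1$ and $\sigma_1+\sigma_2=\pi/2$, which proves the claim.

Now $z=\rho\,\phi^t\varphi^{-1}(z)$ and $w=\rho\,\phi^t\varphi(w)$. One of $z$ and $w$ is nonzero, so $\rho=1$. This contradicts our assumption.

\medskip
\emph{Step 3: The contradiction.}
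Put $\widehat H(z,w):=H(z)+H(w)$. The Hamiltonians
\[
F^t_\sigma:=F_\sigma+\frac{2t}\pi\,\widehat H\circ(\Phi^\delta_\sigma)^{-1}
\]
have Lipschitz gradient, increase with $t$, and generate $\Phi^\delta\circ(\phi^t\times\phi^t)$. Both $|F_\sigma(\zeta)|/|\zeta|^2$ and $|\Phi_\sigma^\delta(\zeta)|/|\zeta|$ are bounded independently of $\delta$. So there are $c_1>0$ and $T$, independent of $\delta$, with
\[
F^0\le\tfrac12c_1|\zeta|^2\le\tfrac12(c_1+4)|\zeta|^2\le F^T .
\]

Choose $\delta$ as in Step~2, and then $b$ so large that all these Hamiltonians are admissible. By Step~2, each $F^t$ with $t\in[0,T]$ is regular. So $X(F^0)\subseteq X(F^T)$ is a homotopy equivalence.

The two middle Hamiltonians generate rotations whose angles differ by $2\pi$. Their sublevel sets are homotopy equivalent to spheres, and the second has larger dimension. So the inclusion $X(F^0)\subseteq X(F^T)$ is null-homotopic, and $X(F^0)$ is contractible. But Step~2 with $t=0$ shows that $\id-\Phi^\delta$ has degree one. This contradicts Lemma~\ref{lem:degree} and proves the first assertion.

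Finally, let $\varphi\ne\id$ be an element of order $k$ of a finite group acting freely, and let $\phi^t(x)=\varphi(x)$. Then $t\ne0$ and $\phi^{kt}(x)=x$. Replacing $t$ by $t+k|t|$ makes it positive. The trajectory then projects to a periodic Reeb orbit in the conjugacy class of $\varphi$.
\end{proof}

\begin{remark}
Every contact form for the standard contact structure on $\Sph^{2n-1}$ comes from a star-shaped hypersurface. So Theorem~\ref{thm:existence} applies to every contact form on every cooriented contact manifold whose universal cover is the standard contact sphere.
\end{remark}

\section{Further Steps}\label{sec:further}

The statement one would most like is that every dynamically convex form on every standard lens space has $n$ simple noncontractible periodic orbits. We have not proved this. Theorem~\ref{thm:main} says nothing about prime powers $m$, in particular about $\mathbb{RP}^{2n-1}$, and our threshold $p_0(n)$ is doubly exponential in $n$.

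The hypothesis on $m$ enters twice. Theorem~\ref{thm:perfect} needs two primes, so that repeated $p$-th powers of a class never become trivial. The primes must be large for Lemma~\ref{lem:sawtooth} and for Step~3 of the proof of Theorem~\ref{thm:main}.

The restriction in Lemma~\ref{lem:sawtooth} cannot simply be dropped. For any even step function $\kappa$, the function $\kappa(\theta)-\kappa(p\theta)$ sums to zero over $\frac1l\Z/\Z$ whenever $p\nmid l$, but in general not for $l=p$. For small primes one therefore needs more information than the indices of the iterates in generating classes.

\appendix
\section{Sums of Step Functions over Roots of Unity}\label{sec:sawtooth}

Let $\saw x:=x-\lfloor x\rfloor-\frac12$ for $x\notin\Z$, and $\saw x:=0$ for $x\in\Z$. In this appendix $\mu$ is the M\"obius function. We use Davenport's theorem \cite{D} that
\begin{equation}\label{eq:davenport}
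\sum_{k\ge1}\frac{\mu(k)}k\saw{kx}=-\frac1\pi\sin2\pi x\qquad\text{uniformly in }x\in\R,
\end{equation}
and the prime number theorem in the form $\sum_k\mu(k)/k=0$. We write $d\mid Q^\infty$ if every prime factor of $d$ divides $Q$.

\begin{lemma}\label{lem:sawtooth}
Let $\Delta$ be an even step function on $\R/\Z$ whose jump function $f(\gamma):=\Delta(\gamma+)-\Delta(\gamma-)$ is nonzero at no more than $M$ points. Let $Q$ be squarefree with at most $r$ prime factors, and let $Q_0$ be the product of those not exceeding $3^rM$. Suppose that
\[
E(l):=\sum_{k\bmod l}\overline\Delta(k/l)
\]
is constant on the positive integers coprime to $Q$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $E(l)=0$ for all $l$ coprime to $Q_0$.
\item Let $N$ be coprime to $Q_0$. The restriction of $f$ to $\frac1N\Z/\Z$ is a linear combination of at most $2^rM$ differences $\delta_{\ell c}-\delta_c$, with $c\in\frac1N\Z/\Z$ and $\ell$ a prime factor of $Q_0$.
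\end{enumerate}
\end{lemma}

\begin{proof}
We have $\overline\Delta(\theta)=\int\Delta+\sum_\gamma f(\gamma)\saw{\gamma-\theta}$. Hence $E(l)=l\int\Delta+\sum_\gamma f(\gamma)\saw{l\gamma}$, and the hypothesis forces $\int\Delta=0$. The function $f$ is odd. Put
\[
\widehat f(k):=\sum_\gamma f(\gamma)e^{2\pi ik\gamma},\qquad\Phi_Q(l):=\sum_{d\mid Q^\infty}\frac{\widehat f(dl)}d .
\]

\emph{Step 1: $\Phi_Q(l)=0$ for $l$ coprime to $Q$.}
The restriction of $\mu$ to the integers coprime to $Q$ is the Dirichlet convolution of $\mu$ with the indicator function of $\{d\mid Q^\infty\}$. By \eqref{eq:davenport} and dominated convergence,
\[
\Phi_Q(l)=-\pi i\sum_{\gcd(k,Q)=1}\frac{\mu(k)}kE(kl).
\]
This vanishes, since $E(kl)$ is constant and $\sum_{\gcd(k,Q)=1}\mu(k)/k=0$.

\medskip
\emph{Step 2: Reformulation.}
For a prime $\ell$ consider the following contractions on the space of summable functions on the discrete group $\R/\Z$.
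\begin{itemize}
\item $\ell_*$ is the push-forward under multiplication by $\ell$.
\item $\Pi_\ell$ is the average over the translations by $\frac1\ell\Z/\Z$.
\item $\sigma_\ell$ is zero on the irrational points. On $\Q/\Z$ it is induced by the automorphism which fixes the $\ell$-primary part and multiplies the other primary parts by $\ell$.
\end{itemize}
These operators commute with each other, except for $\ell_*$ and $\Pi_\ell$ with the same $\ell$. Put
\[
A_\ell:=(1-\sigma_\ell/\ell)(1-\ell_*/\ell)^{-1}.
\]
Both factors are invertible. The Fourier transform of $\prod_{\ell\mid Q}(1-\ell_*/\ell)^{-1}f$ is $\Phi_Q$, and $1-\Pi_\ell$ deletes the frequencies divisible by $\ell$. So the conclusion of Step~1 is equivalent to
\begin{equation}\label{eq:operator}
\prod_{\ell\mid Q}(1-\Pi_\ell)\prod_{\ell\mid Q}A_\ell\,f=0 .
\end{equation}

\emph{Step 3: Equation \eqref{eq:operator} also holds with $Q_0$ in place of $Q$.}
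We claim that $\prod_{\ell\mid Q}A_\ell\,\delta_\gamma$ is nonzero at no more than $3^r$ points of any coset of $\frac1Q\Z/\Z$. If $\gamma$ is irrational, it is supported on multiples of $\gamma$, and these lie in distinct cosets.

Let $\gamma$ be rational, and let $\ell^v$ be the $\ell$-part of its order. The series telescopes to
\begin{equation}\label{eq:telescope}
A_\ell\delta_\gamma=\sum_{j=0}^v\ell^{-j}\delta_{\ell^j\gamma}-\sum_{j=0}^{v-1}\ell^{-j-1}\sigma_\ell\delta_{\ell^j\gamma}.
\end{equation}
Modulo $\frac1Q\Z$, a term with index $j$ has order with $\ell$-part $\ell^{\max(v-j-1,0)}$. The operators for the other primes do not change this. So the coset leaves at most three choices of term for each $\ell$, which proves the claim.

Now let $Q=pQ'$ with $p>3^rM$ prime, and set
\[
f':=\prod_{\ell\mid Q'}(1-\Pi_\ell)\prod_{\ell\mid Q}A_\ell\,f .
\]
By \eqref{eq:operator}, $f'$ is constant on each coset of $\frac1p\Z/\Z$. The $p$ points of such a coset are distinct modulo $\frac1{Q'}\Z$. By the claim, $f'$ is therefore nonzero at no more than $3^rM<p$ of them. Hence $f'=0$. Cancelling $A_p$ gives \eqref{eq:operator} for $Q'$, and we repeat the argument.

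\medskip
\emph{Step 4: We prove \textup{(a)}.}
By Steps~2 and~3, $\Phi_{Q_0}$ vanishes on the integers coprime to $Q_0$. The partial sums of $\sum_k\sin(2\pi kx)/k$ are uniformly bounded. By inclusion and exclusion, this remains true when $k$ is restricted to be coprime to $Q_0$. So we may regroup the Fourier series of $\saw x$ and obtain
\[
E(l)=\frac i\pi\sum_{k\ge1}\frac{\widehat f(kl)}k=\frac i\pi\sum_{\gcd(k,Q_0)=1}\frac{\Phi_{Q_0}(kl)}k=0 .
\]

\emph{Step 5: We prove \textup{(b)}.}
Restrict equation \eqref{eq:operator} for $Q_0$ to $\frac1N\Z/\Z$. The only points which contribute are $\gamma=c+\gamma'$, with $c\in\frac1N\Z/\Z$ and $\gamma'$ of order $\prod_{\ell\mid Q_0}\ell^{v_\ell}$. By \eqref{eq:telescope}, the contribution of such a point is
\[
f(\gamma)\prod_{v_\ell=0}\Bigl(1-\frac1\ell\Bigr)\prod_{v_\ell\ge1}\ell^{-v_\ell}\,\ell_*^{\,v_\ell-1}(\ell_*-1)\,\delta_c .
\]
The points with $\gamma'=0$ together give a nonzero multiple of the restriction of $f$. Each other point gives a combination of at most $2^r$ differences of the required form.
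\end{proof}

\end{document}
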